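\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{q}[thm]{Question}
\newtheorem{defn}[thm]{Definition}
\newtheorem{const}[thm]{Construction}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\cV}{\mathcal V}
\newcommand{\uC}{\underline{\mathbb C}}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Coker}{Coker}

\title[Murthy's complete intersection conjecture]{Counterexamples to Murthy's complete intersection conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

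\begin{document}

\begin{abstract}
We disprove Murthy's complete intersection conjecture over every field and in every codimension $r\geq 3$, with smooth irreducible counterexamples. We also determine the dimensions in which every submanifold of $\C^n$ with trivial normal bundle is a holomorphic complete intersection. In both settings the obstruction is a rank $r-1$ summand of the normal bundle; in the first open holomorphic case we show that it is the only obstruction and enumerate its values.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

An old problem in affine geometry is to compute the least number $\mu(I)$ of generators of an ideal $I$ in a polynomial ring. The conormal module $I/I^2$ gives a first-order approximation, and Nakayama's lemma shows that
\begin{equation}\label{eq:nak}
\mu(I/I^2)\leq \mu(I)\leq \mu(I/I^2)+1.
\end{equation}
The difficulty is to decide between the two values. For a smooth subvariety, the basic case asks whether a trivial normal bundle is enough to make it a complete intersection.

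\begin{q}\label{q:main} Let $r\geq 1$.
\begin{enumerate}
\item[(a)] Let $I$ be an ideal of height $r$ in a polynomial ring over a field, with $I/I^2$ free of rank $r$. Is $\mu(I)=r$?
\item[(b)] Let $X\subset \C^n$ be a closed complex submanifold of codimension $r$ with trivial normal bundle. Is $X$ a holomorphic complete intersection?
\end{enumerate}
\end{q}

An affirmative answer to (a) is Murthy's complete intersection conjecture, from 1975 \cite{Murthy}. Write $m$ for the dimension of the zero set. The conjecture is true for $r\leq 2$, by Serre's construction \cite{Serre} and the Quillen--Suslin theorem. Mohan Kumar proved it for $m\leq r-2$ \cite{MK78}, and Mandal extended his theorem to more general rings \cite{Mandal}. A proof for infinite fields of characteristic different from $2$ was published in \cite{Fasel}, but contains an error \cite{FaselErr}.

For (b), the Oka principle of Forster and Ramspott gives an affirmative answer when $r\leq 2$ or $m\leq 2r-2$; see \cite{FR,Forster,Schneider}. The general case is posed as a problem in \cite{Forstneric01}, and the first case not covered is that of fivefolds in $\C^8$. As far as we know, both parts of Question~\ref{q:main} have remained open. We answer both in the negative.

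\begin{thm}\label{main:alg} Let $k$ be a field and let $r\geq 3$.
\begin{enumerate}
\item[(i)] There is a prime ideal $I$ of height $r$ in a polynomial ring in $2r+1$ variables over $k$ such that $I/I^2$ is free of rank $r$ and $\mu(I)=r+1$. Its zero scheme is isomorphic to an open subset of $\A^{r+1}_k$.
\item[(ii)] Over the rational function field $k(T,S)$, there is an ideal $I$ of height $r$ in $2r-1$ variables, with regular zero scheme, such that $I/I^2$ is free of rank $r$ and $\mu(I)=r+1$. For $r$ odd, there is also such an ideal over $\R$.
\end{enumerate}
\end{thm}

For $r=3$, the ideal in (i) lies in $k[T,x_1,x_2,x_3,w_1,w_2,w_3]$ and is generated by the four polynomials
\begin{gather*}
x_1^3w_1+Tx_2^3w_2+T^2x_3^3w_3-1,\\
x_1w_2-x_2w_1,\qquad x_1w_3-x_3w_1,\qquad x_2w_3-x_3w_2.
\end{gather*}

In the holomorphic setting we can describe the obstruction completely in a range. The statement uses the following terminology.

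\begin{defn}\label{def:adm} Let $X\subset\C^n$ be a closed complex submanifold of codimension $r\geq 3$ with trivial normal bundle $\nu$. Let $\cV(X)$ be the set of isomorphism classes of rank $r-1$ topological bundles $E$ on $X$ such that $E\oplus\uC$ is trivial. We call $X$ \emph{admissible} if it is homotopy equivalent to a CW complex of dimension at most $2r$ and at least one of the groups $H^1(X;\Z)$ and $H^{2r}(X;\Z/2)$ is zero.
\end{defn}

A Stein manifold of complex dimension $m$ has the homotopy type of a complex of dimension at most $m$ \cite{AF}. So $X$ is admissible if $m\leq 2r-1$, or if $m=2r$ and $X$ is simply connected.

\begin{thm}\label{main:hol} Let $r\geq 3$. In \textup{(i)} and \textup{(ii)}, let $X\subset\C^n$ be admissible of codimension $r$.
\begin{enumerate}
\item[(i)] The embedding determines a class $\nu^\flat\in\cV(X)$. The submanifold $X$ is a holomorphic complete intersection if and only if $\nu^\flat$ is trivial.
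\item[(ii)] If $X$ has the homotopy type of a complex of dimension at most $2r-1$, then
\[\cV(X)\cong\Coker\left(c_r\colon K^{-1}(X)\to H^{2r-1}(X;\Z)\right).\]
If the odd integral cohomology of $X$ vanishes, then
\[\cV(X)\cong\begin{cases}0&\text{if $r$ is even};\\ H^{2r}(X;\Z/2)/\Sq^2H^{2r-2}(X;\Z)&\text{if $r$ is odd}.\end{cases}\]
\item[(iii)] There is a smooth affine variety $X\simeq S^{2r-1}$ of dimension $2r-1$ such that each of the $(r-1)!$ elements of $\cV(X)$ is the class $\nu^\flat$ of an algebraic embedding $X\subset\C^{3r-1}$ with trivial normal bundle. For $r$ odd, there is an admissible submanifold $X\simeq S^{2r}$ of $\C^{3r+1}$, of codimension $r$, for which $\nu^\flat$ is the nonzero element of $\cV(X)\cong\Z/2$.
\end{enumerate}
\end{thm}

For instance, the fivefold
\[\{x_1y_1+x_2y_2+x_3w_3=1,\quad x_iw_j=x_jw_i\ \ (1\leq i<j\leq 3)\}\subset\C^8\]
has trivial normal bundle and is not a holomorphic complete intersection. The two theorems show that the classical ranges cannot be enlarged.

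\begin{cor}\label{main:ranges} Fix $r\geq1$ and $m\geq 0$.
\begin{enumerate}
\item[(i)] Question~\ref{q:main}(a) has an affirmative answer for all fields and all ideals of height $r$ and dimension $m$ if and only if $r\leq 2$ or $m\leq r-2$.
\item[(ii)] Question~\ref{q:main}(b) has an affirmative answer for all submanifolds of codimension $r$ and dimension $m$ if and only if $r\leq 2$ or $m\leq 2r-2$.
\end{enumerate}
\end{cor}

\begin{rmk} Since $r+1\leq 2r-2$, the complex varieties in Theorem~\ref{main:alg}(i) are holomorphic complete intersections, although they are not algebraic ones. Over an algebraically closed field, our results do not decide Question~\ref{q:main}(a) in the two dimensions $m=r-1$ and $m=r$.
\end{rmk}

The mechanism is the same in both theorems. Suppose that $X$ can be pushed off itself along a normal vector field and then contracted in its complement. If $X$ is a complete intersection, the quotient of the normal bundle by that vector field must be trivial. Triviality of the normal bundle only says that this quotient is \emph{stably} trivial. The problem therefore becomes one about the rank $r-1$ representatives of a fixed stable class.

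\subsection{Other related work}

We take our approach to such representatives from Opie's enumeration of rank $n$ bundles on $\C P^{n+1}$ \cite{Opie}, which extends work of Atiyah and Rees \cite{AR} and of Hu \cite{Hu}. Opie views them as lifts through a two-stage tower, computes the action of the fundamental group of a mapping space by a coaction formula, and obtains the count as a cokernel. Here that fundamental group is the group of changes of framing of the normal bundle, and the embedding singles out one element of the cokernel. The dependence on parity in Theorem~\ref{main:hol}(ii) is the one found in \cite{Opie}, with $n=r-1$ and vanishing Chern classes. For counts in corank two, see \cite{HO}.

Our stably free modules are variants of those of Mohan Kumar \cite{MK85}, and the patching and Chow group argument in Proposition~\ref{prop:row} is adapted from his. His examples have prime rank. We need examples of every rank at least two, and we need them on open subsets of affine space. Stably free modules have been used before to produce inequivalent embeddings of affine varieties, by Jelonek \cite{Jelonek}. The class $\nu^\flat$ is an analogue of the Seifert framing in knot theory. Finally, ideals as in Question~\ref{q:main}(a) are always \emph{set-theoretic} complete intersections, by a theorem of Boraty\'nski \cite{Boratynski}.

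\subsection{Outline}

In Section~\ref{sec:conormal}, we give two constructions that turn a non-completable unimodular row into a counterexample to Murthy's conjecture. In Section~\ref{sec:rows}, we produce suitable rows and prove Theorem~\ref{main:alg}. In Section~\ref{sec:post}, we define $\nu^\flat$ and prove parts (i) and (ii) of Theorem~\ref{main:hol}. In Section~\ref{sec:realize}, we compute $\nu^\flat$ in examples, which gives part (iii) and Corollary~\ref{main:ranges}. Appendix~\ref{app} contains a congruence for Chern classes that is used in Section~\ref{sec:rows}. The proof of Theorem~\ref{main:alg} does not depend on Sections~\ref{sec:post} and~\ref{sec:realize}.

\subsection{Notation and conventions}
\begin{itemize}
\item Rings are commutative and Noetherian, and modules are finitely generated.
\item A row $v\in A^r$ is \emph{unimodular} if its entries generate the unit ideal. In that case $P(v)$ denotes the kernel of $a\mapsto\sum a_iv_i$ on $A^r$, so that $A\oplus P(v)\cong A^r$. The row is \emph{completable} if it is the first column of an invertible matrix, or equivalently if $P(v)$ is free.
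\item Submanifolds have pure dimension. A \emph{holomorphic complete intersection} of codimension $r$ is the zero set of a holomorphic map $\C^n\to\C^r$ that has rank $r$ at each of its zeros.
\item We write $[X,Y]$ for free homotopy classes of maps, $\uC$ for the trivial line bundle, and $e_1$ for the first standard basis vector.
\item We write $K^{-1}(X)=[X,U]$. The map $c_r\colon K^{-1}(X)\to H^{2r-1}(X;\Z)$ is given by the cohomology suspension of the universal $r$-th Chern class.
\end{itemize}

\section{The conormal module along a path}\label{sec:conormal}

We use two standard results on projective modules.

\begin{thm}[{\cite{Quillen,Suslin,Lindel}}]\label{thm:QSL}
Projective modules over a polynomial ring over a field are free. If $A$ is regular and essentially of finite type over a field, then every projective $A[t]$-module is extended from $A$.
\end{thm}

In particular, for such a ring $A$ and a unimodular row $u\in A[t]^r$, we have
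\begin{equation}\label{eq:homotopy}
P(u(0))\cong P(u(1)).
\end{equation}

Let $I$ be an ideal in a ring $R$, and let $\Phi\colon R\to A[t]$ be a homomorphism with $\Phi(I)A[t]=tA[t]$. Geometrically, $\Phi$ is a family of paths that leave $V(I)$ transversely at time zero and never return. Write $\Phi_0$ and $\Phi_1$ for its values at $t=0$ and $t=1$. Then $\Phi_0$ makes $A$ an $R/I$-algebra, and the initial velocity is the $A$-linear surjection
\[\delta_\Phi\colon (I/I^2)\otimes_{R/I}A\to A,\qquad f\mapsto \left(\Phi(f)/t\right)|_{t=0}.\]

\begin{lemma}\label{lem:key} Let $A$ be regular and essentially of finite type over a field, and let $\Phi$ be as above. Suppose that $I/I^2$ is free of rank $r$ and that $I$ is generated by $f=(f_1,\ldots,f_r)$. Then
\[\ker\delta_\Phi\cong P(\Phi_1(f)).\]
\end{lemma}
\begin{proof}
Write $\Phi(f)=tu$ with $u\in A[t]^r$. The entries of $tu$ generate $tA[t]$ and $t$ is not a zero divisor, so $u$ is unimodular. The $r$ generators $f_i$ of the free module $I/I^2$ form a basis, and in this basis $\delta_\Phi$ is the row $u(0)$. Since $u(1)=\Phi_1(f)$, the claim follows from \eqref{eq:homotopy}.
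\end{proof}

We now build ideals for which $\ker\delta_\Phi$ is a prescribed module.

\begin{const}\label{const} Let $B$ be a polynomial ring over a field $k$, let $v\in B^r$, and let $s\geq 0$. Choose elements $b_1,\ldots,b_s,c_1,\ldots,c_r$ in the radical of the ideal $(v_1,\ldots,v_r)$, and assume that $b_1,\ldots,b_s,\sum_i c_iv_i$ are not all zero. In $R=B[y_1,\ldots,y_s,w_1,\ldots,w_r]$, put
\[\ell=\sum_j b_jy_j+\sum_i c_iw_i,\qquad m_{ij}=v_iw_j-v_jw_i,\]
and let $I$ be the ideal generated by $\ell-1$ and all the $m_{ij}$. Let $A=R/I$.
\end{const}

\begin{lemma}\label{lem:structure} In Construction~\ref{const}, the row $v$ is unimodular over $A$, and $w\mapsto\lambda v$ defines an isomorphism
\begin{equation}\label{eq:A}
A\cong B[y,\lambda]\Big/\Big(\sum_j b_jy_j+\lambda\sum_ic_iv_i-1\Big).
\end{equation}
The ring $A$ is a smooth domain and $I$ has height $r$. There is an isomorphism $A\oplus P(v)\cong I/I^2$ that sends the generator of $A$ to $\ell-1$ and sends $P(v)$ onto the submodule generated by the $m_{ij}$. In particular, $I/I^2$ is free of rank $r$.
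\end{lemma}
\begin{proof}
On either side of \eqref{eq:A}, the element $1$ lies in the radical of $(v_1,\ldots,v_r)$, so $v$ is unimodular. Choose $\alpha\in A^r$ with $\sum\alpha_jv_j=1$. The relations $m_{ij}=0$ give $w_i=(\sum_j\alpha_jw_j)v_i$ in $A$. Hence $\lambda\mapsto\sum_j\alpha_jw_j$ defines an inverse to the stated map.

By \eqref{eq:A}, $\Spec A$ is a Zariski locally trivial bundle with fiber $\A^s$ over the nonempty open subset of $\Spec B$ on which $b_1,\ldots,b_s,\sum c_iv_i$ do not all vanish. So $A$ is a smooth domain of dimension $\dim B+s=\dim R-r$, and $I/I^2$ is projective of rank $r$.

The Koszul complex of a unimodular row is exact, so $P(v)$ is the cokernel of contraction with $v$ as a map $\Lambda^3A^r\to\Lambda^2A^r$. The identities
\[v_im_{jl}-v_jm_{il}+v_lm_{ij}=0\]
show that $e_i\wedge e_j\mapsto m_{ij}$ induces a map $P(v)\to I/I^2$. Together with $\ell-1$, it gives a surjection $A\oplus P(v)\to I/I^2$. Both modules are projective of rank $r$, so this is an isomorphism.
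\end{proof}

\begin{prop}\label{prop:irred} In Construction~\ref{const}, if $v$ is not completable over $A$, then $\mu(I)=r+1$.
\end{prop}
\begin{proof}
Let $\Phi\colon R\to A[t]$ be the $B$-algebra homomorphism given by
\begin{equation}\label{eq:Phi}
y_j\mapsto(1-t)y_j,\qquad w_i\mapsto(1-t)w_i.
\end{equation}
Then $\Phi(\ell-1)=-t$ and $\Phi(m_{ij})=0$. Thus $\Phi(I)A[t]=tA[t]$, and Lemma~\ref{lem:structure} shows that $\ker\delta_\Phi\cong P(v)$.

Suppose that $f=(f_1,\ldots,f_r)$ generates $I$. The map $\Phi_1$ factors as $R\to B\to A$, where the first map sets $y$ and $w$ equal to zero. This first map sends $\ell-1$ to $-1$, so it sends $f$ to a unimodular row over $B$. That row is completable by Theorem~\ref{thm:QSL}, and so $P(\Phi_1(f))$ is free. By Lemma~\ref{lem:key}, $P(v)$ is free, a contradiction. The result now follows from \eqref{eq:nak}.
\end{proof}

The second construction gives a zero scheme that is not connected, but it needs fewer variables.

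\begin{prop}\label{prop:two} Let $F$ be a field. Let $g\in F[x_1,\ldots,x_r]$ be a nonconstant polynomial such that $g(0)\neq0$ and $A=F[x]/(g)$ is regular. In $R=F[x_1,\ldots,x_r,z_1,\ldots,z_{r-1}]$, let
\[I_1=(g,z_1,\ldots,z_{r-1}),\qquad I_2=(x_1,\ldots,x_r),\qquad I=I_1\cap I_2.\]
Then $R/I$ is regular, $I$ has height $r$, and $I/I^2$ is free of rank $r$. If $x=(x_1,\ldots,x_r)$ is not completable over $A$, then $\mu(I)=r+1$.
\end{prop}
\begin{proof}
The ideals $I_1$ and $I_2$ are comaximal, and each is generated by a regular sequence of length $r$. This gives the first assertions, and also $I=I_1I_2$.

Define $\Phi\colon R\to A[t]$ by $x_i\mapsto x_i$, $z_1\mapsto t$, and $z_j\mapsto0$ for $j>1$. The image of $I_1$ generates $tA[t]$ and the image of $I_2$ generates the unit ideal, so $\Phi(I)A[t]=tA[t]$. The module $(I/I^2)\otimes A=I_1/I_1^2$ has basis $g,z_1,\ldots,z_{r-1}$, and $\delta_\Phi$ is the coordinate of $z_1$. Hence $\ker\delta_\Phi$ is free.

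Suppose that $f=(f_1,\ldots,f_r)$ generates $I$, and put $\bar f(x)=f(x,1,0,\ldots,0)$. By Lemma~\ref{lem:key}, the module $P(\bar f)$ over $A$ is free. The entries of $\bar f$ generate the ideal $(x_1,\ldots,x_r)$ of $F[x]$. Therefore the entries of $u(t)=\bar f(tx)/t$ are polynomials that generate the ideal $(x_1,\ldots,x_r)$ of $F[x,t]$, and $u$ is unimodular over $A[t]$. We have $u(1)=\bar f$ and $u(0)=Mx$, where $M\in GL_r(F)$ is the Jacobian matrix of $\bar f$ at the origin. By \eqref{eq:homotopy}, the module $P(x)\cong P(Mx)\cong P(\bar f)$ is free. If $x$ is not completable, we conclude from \eqref{eq:nak} that $\mu(I)=r+1$.
\end{proof}

\section{Non-completable rows on open subsets of affine space}\label{sec:rows}

The aim of this section is to prove Theorem~\ref{main:alg}. Fix $r\geq3$ and a prime $p$ dividing $r-1$. Thus $p<r$ and $p\nmid r$.

\begin{prop}\label{prop:row} Let $K$ be a field and let $h\in K[x_1,\ldots,x_r]$ be nonconstant with $h(0)=0$. Let $C\subset\PP^{r-1}_K$ be the hypersurface defined by the homogeneous part of $h$ of top degree. If the degree of every closed point of $C$ is divisible by $p$, then the unimodular row $x=(x_1,\ldots,x_r)$ is not completable over $K[x][1/h]$.
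\end{prop}
\begin{proof}
Let $H\subset\PP^r_K$ be the hyperplane at infinity and let $D$ be the hypersurface defined by the homogenization of $h$, so that $D\cap H=C$. Put
\[W_1=\PP^r\smallsetminus H,\qquad W_2=\PP^r\smallsetminus D,\qquad W=W_1\cup W_2=\PP^r\smallsetminus C.\]
Then $W_1\cap W_2=\Spec K[x][1/h]$.

Suppose that $x=Me_1$ for an invertible matrix $M$ over $K[x][1/h]$. Use $M$ to glue the trivial rank $r$ bundles on $W_1$ and $W_2$ to a bundle $E$ on $W$. The section $x$ on $W_1$ and the section $e_1$ on $W_2$ glue to a section of $E$, whose zero scheme is the origin of $W_1$. Hence $c_r(E)\in\CH^r(W)$ is the class of a rational point \cite[Proposition 14.1]{Fulton}.

The restriction $K_0(\PP^r)\to K_0(W)$ is surjective, so we can choose $\xi\in K_0(\PP^r)$ restricting to $[E]$. Let $a_j\in\Z\cong\CH^j(\PP^r)$ be its $j$-th Chern class. By the localization sequence for Chow groups \cite[Proposition 1.8]{Fulton}, $a_r-1$ is the degree of a zero-cycle on $C$. So
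\[a_r\equiv1\pmod p.\]

Now let $1\leq j\leq r-1$. Since $E$ is trivial on $W_2$, the localization sequence shows that $a_j$ is the degree of a cycle of dimension $r-j\geq1$ on $D$. Intersect this cycle with $H$, and then with $r-j-1$ further hyperplane classes. The result is a zero-cycle class of degree $a_j$ on $C$. So $p$ divides $a_1,\ldots,a_{r-1}$. By Lemma~\ref{lem:schwarz}, $p$ also divides $a_r$, which is a contradiction.
\end{proof}

Let $k$ be any field. Fix a power $e$ of $p$ with $e\geq r$, and from now on put
\begin{equation}\label{eq:h}
h=x_1^e+Tx_2^e+\cdots+T^{r-1}x_r^e\in k[T,x_1,\ldots,x_r].
\end{equation}

\begin{lemma}\label{lem:index} Over $K=k(T)$, every closed point of the hypersurface $\{h=0\}\subset\PP^{r-1}_K$ has degree divisible by $p$.
\end{lemma}
\begin{proof}
Let $L$ be the residue field of a closed point, and choose homogeneous coordinates $x_i\in L$ for the point. Consider a normalized discrete valuation of $L$ lying over the $T$-adic valuation, with ramification index $\epsilon$. Since $h(x)=0$, two nonzero terms $T^{i-1}x_i^e$ and $T^{j-1}x_j^e$ with $i\neq j$ have the same valuation. So $e$ divides $(i-j)\epsilon$. As $0<|i-j|<e$ and $e$ is a power of $p$, it follows that $p$ divides $\epsilon$.

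The integral closure of $k[T]$ in $L$ is finite over $k[T]$. Therefore $[L:K]$ is the sum, over these valuations, of the ramification index times the residue degree. Each summand is divisible by $p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:alg}]
For (i), apply Construction~\ref{const} with
\[B=k[T,x_1,\ldots,x_r],\qquad v=x,\qquad s=0,\qquad \ell=\sum_{i=1}^rT^{i-1}x_i^{e-1}w_i.\]
The ring $R$ has $2r+1$ variables, and $A\cong B[1/h]$ by \eqref{eq:A}. By Proposition~\ref{prop:row} and Lemma~\ref{lem:index}, the row $x$ is not completable over the localization $k(T)[x][1/h]$ of $A$. So it is not completable over $A$. Lemma~\ref{lem:structure} and Proposition~\ref{prop:irred} now give (i).

For (ii), let $K=k(T)$, $F=K(S)$ and $g=h-S$. The ring $A=F[x]/(g)$ is the localization of $K[x]$ at the nonzero elements of $K[h]$, and in particular it is regular. If $x$ were completable over $A$, it would be completable over $K[x][1/(h\,\psi(h))]$ for some nonzero one-variable polynomial $\psi$ over $K$. The polynomial $h\,\psi(h)$ vanishes at the origin, and its part of top degree is a nonzero scalar times a power of $h$. This contradicts Proposition~\ref{prop:row} and Lemma~\ref{lem:index}. So Proposition~\ref{prop:two} applies.

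Finally, let $r$ be odd, and take $F=\R$ and $g=x_1^2+\cdots+x_r^2-1$. A completion of $x$ over $A$ would trivialize the tangent bundle of the even-dimensional sphere $S^{r-1}$. So Proposition~\ref{prop:two} applies in this case too.
\end{proof}

\section{The Postnikov tower for $S^{2r-1}$ through dimension $2r$}\label{sec:post}

Fix $r\geq3$ and put $q=2r-1$. Let $\Pi^*$ be the unreduced cohomology theory represented by the Postnikov truncation $\tau_{\leq1}\mathbb S$ of the sphere spectrum. By the Freudenthal suspension theorem, $\Pi^q$ is represented by the two-stage space $G=\tau_{\leq 2r}S^q$. Its $k$-invariant is $\Sq^2$, so for every CW complex $W$ there is an exact sequence
\begin{equation}\label{eq:steenrod}
H^{2r-2}(W;\Z)\xrightarrow{\Sq^2}H^{2r}(W;\Z/2)\to\Pi^q(W)\to H^q(W;\Z).
\end{equation}
A map $\sigma\colon W\to S^q$ has a class $[\sigma]\in\Pi^q(W)$. If $\dim W\leq 2r$, this gives a bijection $[W,S^q]\cong\Pi^q(W)$.

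Throughout this section, $X\subset\C^n$ is admissible of codimension $r$. Choose a closed tubular neighborhood $N$, identified with a disc bundle in $\nu$. Let $\pi\colon\Sigma\to X$ be its boundary sphere bundle, and let $Y$ be the complement of its interior. Tubular neighborhoods are unique up to shrinking and isotopy, so the choice will not matter. Since $\C^n=N\cup_\Sigma Y$ is contractible, the Mayer--Vietoris sequence gives an isomorphism
\begin{equation}\label{eq:MV}
\Pi^q(X)\oplus\Pi^q(Y)\xrightarrow{\ \cong\ }\Pi^q(\Sigma).
\end{equation}
There is a compatible isomorphism in integral cohomology.

\begin{defn}\label{def:a} A \emph{framing} is a continuous complex-linear trivialization $\varphi$ of $\nu$. It defines a map $F_\varphi\colon\Sigma\to S^q$ by $u\mapsto\varphi(u)/|\varphi(u)|$. Let $a(\varphi)\in\Pi^q(X)$ and $b(\varphi)\in\Pi^q(Y)$ be the unique classes with
\[[F_\varphi]=\pi^*a(\varphi)+b(\varphi)|_\Sigma.\]
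\end{defn}

The analytic input is the following Oka principle.

\begin{thm}[{\cite{FR}; see also \cite{Forstneric01} and \cite[Chapter 8]{ForstnericBook}}]\label{thm:FR} Let $Z\subset\C^n$ be a closed complex submanifold of codimension $r$. Suppose that $Z$ is the zero set of a continuous map $\C^n\to\C^r$ that is holomorphic and of rank $r$ near $Z$. Then $Z$ is a holomorphic complete intersection.
\end{thm}

\begin{prop}\label{prop:criterion} The submanifold $X$ is a holomorphic complete intersection if and only if $a(\varphi)=0$ for some framing $\varphi$.
\end{prop}
\begin{proof}
Let $f\colon\C^n\to\C^r$ be a holomorphic map that vanishes on $X$ and whose derivative induces a framing $\varphi$. After shrinking $N$, the straight-line homotopy from $f$ to $\varphi$ has no zeros on $N\smallsetminus X$. So $f/|f|$ is homotopic to $F_\varphi$ on $\Sigma$. If the zero set of $f$ is exactly $X$, then $f/|f|$ extends over $Y$, and hence $a(\varphi)=0$.

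Conversely, suppose that $a(\varphi)=0$. By Grauert's Oka principle \cite{Grauert}, we may deform $\varphi$ to a holomorphic framing. By Cartan's Theorem B, it is then induced by a map $f$ as above, possibly with extra zeros outside $N$. The class of $f/|f|$ on $\Sigma$ is the restriction of $b(\varphi)$, so the composite $\Sigma\to S^q\to G$ extends over $Y$.

We lift this extension to $S^q$, relative to $\Sigma$. The homotopy groups $\pi_j$ of the fiber of $S^q\to G$ vanish for $j\leq2r$. For $j>2r$, the obstruction lies in
\[H^{j+1}(Y,\Sigma;\pi_j)\cong H^{j+1}(\C^n,N;\pi_j)\cong H^j(X;\pi_j)=0.\]
Thus $f|_N$ extends to a continuous map on $\C^n$ with no zeros on $Y$, and Theorem~\ref{thm:FR} applies.
\end{proof}

To use this criterion, we must know how $a(\varphi)$ depends on $\varphi$. The group $[X,U(r)]$, which is the fundamental group of the space of maps $X\to BU(r)$ at the trivial bundle, acts transitively on the homotopy classes of framings. We compute its effect from the coaction on the fundamental class of $S^q$, following the method of \cite[Section 3]{Opie}. For $g\colon W\to U(r)$, put
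\[\theta(g)=[ge_1]\in\Pi^q(W).\]

\begin{lemma}\label{lem:coaction} Let $W$ be a CW complex, with maps $g\colon W\to U(r)$ and $\sigma\colon W\to S^q$. The class
\[[g\sigma]-[\sigma]-\theta(g)\in\Pi^q(W)\]
maps to zero in $H^q(W;\Z)$. It is zero if $\det g$ is null-homotopic.
\end{lemma}
\begin{proof}
If $\det g$ is null-homotopic, then $g$ deforms into $SU(r)$. So it is enough to treat the universal cases $W=\Gamma\times S^q$, where $\Gamma$ is $U(r)$ or $SU(r)$ and $g$ and $\sigma$ are the projections. The class restricts to zero on $\Gamma\vee S^q$, and therefore comes from
\[\widetilde\Pi^q(\Gamma\wedge S^q)\cong\widetilde\Pi^0(\Gamma).\]
Its image in integral cohomology comes from $\widetilde H^0(\Gamma;\Z)=0$. Moreover $\widetilde\Pi^0(\Gamma)$ is a quotient of $H^1(\Gamma;\Z/2)$, which vanishes for $\Gamma=SU(r)$.
\end{proof}

\begin{cor}\label{cor:action} For all $g\colon X\to U(r)$, all $\sigma\colon X\to S^q$ and all framings $\varphi$, we have
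\[[g\sigma]=[\sigma]+\theta(g)\qquad\text{and}\qquad a(g\varphi)=a(\varphi)+\theta(g).\]
In particular, $\theta\colon[X,U(r)]\to\Pi^q(X)$ is a homomorphism.
\end{cor}
\begin{proof}
Note that $F_{g\varphi}=(g\circ\pi)F_\varphi$. Apply Lemma~\ref{lem:coaction} on $X$ and on $\Sigma$, and in the second case take the first component in \eqref{eq:MV}. If $H^1(X;\Z)=0$, then $\det g$ is null-homotopic and both identities follow. Otherwise $H^{2r}(X;\Z/2)=0$. Then $\Pi^q(X)$ injects into $H^q(X;\Z)$ by \eqref{eq:steenrod}, and the identities hold there. For the last statement, take $\sigma=g'e_1$.
\end{proof}

\begin{lemma}\label{lem:coker} Sending $\sigma\colon X\to S^q$ to its orthogonal complement $\sigma^\perp\subset X\times\C^r$ induces a bijection $\Coker\theta\cong\cV(X)$. The zero class corresponds to the trivial bundle.
\end{lemma}
\begin{proof}
Every element of $\cV(X)$ has the form $\sigma^\perp$, and homotopic maps have isomorphic complements. An isometry $\sigma^\perp\cong\tau^\perp$ extends to a map $g\colon X\to U(r)$ with $g\sigma=\tau$, and such a $g$ restricts to an isometry. So $\cV(X)$ is the set of orbits of $[X,U(r)]$ on $[X,S^q]\cong\Pi^q(X)$. By Corollary~\ref{cor:action}, the orbits are the cosets of the image of $\theta$.
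\end{proof}

\begin{defn} Let $\nu^\flat\in\cV(X)$ be the bundle that corresponds to the class of $a(\varphi)$ in $\Coker\theta$.
\end{defn}

By Corollary~\ref{cor:action}, the classes $a(\varphi)$ form exactly one coset of the image of $\theta$. So $\nu^\flat$ is well defined, and it is trivial if and only if some $a(\varphi)$ is zero. Together with Proposition~\ref{prop:criterion}, this proves Theorem~\ref{main:hol}(i).

\subsection{The number of possible obstructions}

We recall from \cite{Bott,Kervaire} that
\begin{equation}\label{eq:groups}
\pi_{2r-2}U(r-1)\cong\Z/(r-1)!,\qquad \pi_{2r-1}U(r-1)\cong\begin{cases}0&\text{if $r$ is even};\\ \Z/2&\text{if $r$ is odd}.\end{cases}
\end{equation}
We also have $\pi_{2r-2}U(r)=0$ and $\pi_{2r-1}U(r)\cong\Z$. The exact sequence of the fibration $U(r-1)\to U(r)\to S^q$ then shows two things. First, $\pi_qU(r)\to\pi_qS^q$ has cokernel $\Z/(r-1)!$. Second, the map
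\begin{equation}\label{eq:eta}
\pi_{2r}U(r)\to\pi_{2r}S^q\cong\Z/2
\end{equation}
is surjective for $r$ even and zero for $r$ odd.

\begin{proof}[Proof of Theorem~\ref{main:hol}\textup{(ii)}]
By Lemma~\ref{lem:coker}, we must compute $\Coker\theta$. Replace $X$ by a CW complex of the stated dimension, and recall that $U(r)\to U$ is $2r$-connected.

Suppose that $\dim X\leq q$. Then $[X,U(r)]\cong K^{-1}(X)$, and $\Pi^q(X)\cong H^q(X;\Z)$ by Hopf's theorem. Since $c_r$ is the Euler class on $BU(r)$, its suspension is, up to sign, the pullback to $U(r)$ of the generator of $H^q(S^q;\Z)$. So $\theta=\pm c_r$.

Now suppose that $\dim X\leq2r$ and that the odd integral cohomology of $X$ vanishes. By \eqref{eq:steenrod},
\[\Pi^q(X)\cong H^{2r}(X;\Z/2)/\Sq^2H^{2r-2}(X;\Z).\]
The Atiyah--Hirzebruch spectral sequence gives $K^{-1}(X)=0$, so every map $X\to U(r)$ is null-homotopic on the $q$-skeleton $X^{(q)}$. By Hopf's theorem, the same is true of every map $X\to S^q$. Maps of both kinds therefore factor, up to homotopy, through $X/X^{(q)}$, which is a wedge of $2r$-spheres. It follows from \eqref{eq:eta} that $\theta$ is surjective for $r$ even and zero for $r$ odd.
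\end{proof}

\section{Realizing the obstruction}\label{sec:realize}

It remains to prove Theorem~\ref{main:hol}(iii) and Corollary~\ref{main:ranges}. We compute $\nu^\flat$ with a topological counterpart of Lemma~\ref{lem:key}.

\begin{lemma}\label{lem:recognize} Let $X\subset\C^n$ be admissible, and let $\Psi\colon X\times[0,1]\to\C^n$ be a smooth homotopy that starts at the inclusion. Suppose that:
\begin{itemize}
\item the initial velocity of $\Psi$ projects to a nowhere zero section $\sigma$ of $\nu$;
\item $\Psi(x,t)\notin X$ for $t>0$; and
\item $\Psi(-,1)$ is null-homotopic in $\C^n\smallsetminus X$.
\end{itemize}
Then $\nu^\flat\cong\nu/\C\sigma$.
\end{lemma}
\begin{proof}
Rescale $\sigma$ to a section $\hat\sigma\colon X\to\Sigma$. As a map to $\C^n\smallsetminus X$, it is homotopic to $x\mapsto\Psi(x,\varepsil(x))$ for a sufficiently small positive function $\varepsilon$, and hence to $\Psi(-,1)$. The inclusion $Y\subset\C^n\smallsetminus X$ is a homotopy equivalence, so $\hat\sigma^*b(\varphi)=0$ for every framing $\varphi$. Pulling back the identity in Definition~\ref{def:a} along $\hat\sigma$ gives $a(\varphi)=[F_\varphi\circ\hat\sigma]$. The framing identifies the orthogonal complement of $F_\varphi\circ\hat\sigma$ with $\nu/\C\sigma$.
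\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:hol}\textup{(iii)}]
For $d\geq1$, apply Construction~\ref{const} with $B=\C[x_1,\ldots,x_r]$, $s=r-1$, and
\[v=(x_1^d,x_2,\ldots,x_r),\qquad \ell=x_1y_1+\cdots+x_{r-1}y_{r-1}+x_rw_r.\]
By Lemma~\ref{lem:structure}, we obtain an embedding in $\C^{3r-1}$, with trivial normal bundle, of the variety
\[X=\{x_1y_1+\cdots+x_{r-1}y_{r-1}+\lambda x_r^2=1\}.\]
This variety has dimension $2r-1$ and does not depend on $d$. The map $x\colon X\to\C^r\smallsetminus0$ is a bundle of affine spaces. So $X\simeq S^q$, the map $v\colon X\to\C^r\smallsetminus0$ has degree $d$, and $\cV(X)\cong\Z/(r-1)!$ by Lemma~\ref{lem:coker} and \eqref{eq:groups}.

Consider the homotopy $\Psi(x,y,w,t)=(x,(1-t)y,(1-t)w)$ from \eqref{eq:Phi}. We have $\ell\circ\Psi=1-t$, and $\Psi(-,1)$ takes values in the contractible subset $\C^r\times0$ of the complement of $X$. So Lemma~\ref{lem:recognize} applies. The initial velocity is the functional $\delta_\Phi$ on the conormal bundle, so $\nu/\C\sigma$ is dual to $\ker\delta_\Phi\cong P(v)$. Therefore
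\[\nu^\flat\cong(X\times\C^r)/\C v\cong v^\perp,\]
which is the class $d\in\Z/(r-1)!$. Varying $d$ gives every class.

Now let $r$ be odd, and let $Q=\{\sum z_i^2=1\}\subset\C^{2r+1}$, so that $Q\simeq S^{2r}$. The manifold $\C^r\smallsetminus0$ is homogeneous under $GL_r(\C)$. By Grauert's Oka principle \cite[Chapter 5]{ForstnericBook}, the nonzero element of $\pi_{2r}S^q$ is represented by a holomorphic map $v\colon Q\to\C^r\smallsetminus0$. Put
\[X=\{(z,w)\in Q\times\C^r\mid w\in\C v(z)\}\subset\C^{3r+1}.\]
This is a closed submanifold of codimension $r$, isomorphic to $Q\times\C$. Its normal bundle in $Q\times\C^r$ is $v^\perp$. So $\nu\cong\uC\oplus v^\perp$ is trivial, and $X$ is admissible.

The homotopy $\Psi(z,w,t)=((1-t)z,w)$ leaves $Q\times\C^r$ transversely, does not return to it, and ends in $0\times\C^r$. By Lemma~\ref{lem:recognize}, $\nu^\flat\cong v^\perp$. We saw in the proof of part (ii) that $\theta=0$ in this case, so $v^\perp$ is the nonzero element of $\cV(X)\cong\Z/2$.
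\end{proof}

\begin{proof}[Proof of Corollary~\ref{main:ranges}]
The affirmative statements are the known results recalled after Question~\ref{q:main}. For $r\geq3$, Theorem~\ref{main:alg}(ii) gives an algebraic counterexample with $m=r-1$. Parts (i) and (iii) of Theorem~\ref{main:hol} give a holomorphic counterexample with $m=2r-1$. In either setting, if $X\subset\A^n$ is a counterexample, then so is $X\times\A^1\subset\A^{n+1}$, because $r$ defining equations for the product restrict to $r$ defining equations for $X$. This gives all larger values of $m$.
\end{proof}

\appendix

\section{A Schwarzenberger congruence}\label{app}

The Chern classes of a bundle on projective space satisfy the integrality conditions of Schwarzenberger; see \cite[Appendix A]{Opie}. We need one well-known consequence, and we include a proof that works over any field.

\begin{lemma}\label{lem:schwarz} Let $K$ be a field, and let $p<r$ be a prime that does not divide $r$. Let $\xi\in K_0(\PP^r_K)$ have Chern classes $a_1,\ldots,a_r\in\Z$. If $p$ divides $a_1,\ldots,a_{r-1}$, then $p$ divides $a_r$.
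\end{lemma}
\begin{proof}
Write $\xi=\sum_in_i[\mathcal O(d_i)]$ with $n_i,d_i\in\Z$, and put $s_j=\sum_in_id_i^{\,j}$. For $1\leq j\leq r$, Newton's identities read
\[s_j-a_1s_{j-1}+\cdots+(-1)^{j-1}a_{j-1}s_1+(-1)^jja_j=0.\]
Modulo $p$, they give $s_j\equiv0$ for $1\leq j\leq r-1$, and $s_r\equiv(-1)^{r-1}ra_r$. Since $1\leq r-p+1\leq r-1$, Fermat's little theorem gives $s_r\equiv s_{r-p+1}\equiv0$. So $p$ divides $ra_r$, and hence $a_r$.
\end{proof}

\end{document}
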